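\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{maintheo}{{\sc Theorem}}
\newtheorem{maincor}[maintheo]{{\sc Corollary}}
\newtheorem{maindefn}[maintheo]{{\sc Definition}}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbf R}}
\newcommand{\scal}{{\mathcal S}}
\newcommand{\ocal}{{\mathcal O}}
\newcommand{\ecal}{{\mathcal E}}
\newcommand{\pcal}{{\mathcal P}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[Asymptotic freeness after the Ehrenfest time]
{Asymptotic freeness after the Ehrenfest time on negatively curved surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

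\begin{abstract}
A chaotic quantum evolution is expected to make observables at distant times freely independent. We prove that this happens on every compact oriented surface of non-constant negative curvature. Let $t_E=\chi^{-1}\log\lambda$, where $\chi$ is the Lyapunov exponent of the Liouville measure. In the average over eigenfunctions of frequency at most $\lambda$, pseudodifferential operators $A(t)$ and $B$ are asymptotically independent in the classical sense when $t/t_E\to\alpha\in(0,1)$, and asymptotically free when $\alpha\in(1,4/3)$. In the second range the out-of-time-order correlators of all orders vanish. No randomness is added to the system.
\end{abstract}

\maketitle

\section{Introduction}

The geodesic flow of a compact negatively curved surface is mixing, so classical observables separated by a long time are nearly independent. For the quantum flow, another kind of independence is expected to take over once wave packets have spread. If the propagator were a Haar random unitary, an evolved observable $A(t)$ and a static one $B$ would be asymptotically free, by Voiculescu's theorem \cite{V}. It is conjectured that the propagator of a single, non-random chaotic system has the same effect; see \cite[\S 3.3]{C} and \cite{FKP,GGW}. The difficulty is that freeness can only appear after the Ehrenfest time, when $A(t)$ and $B$ no longer belong to a common symbol calculus.

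Our main result, Theorem \ref{t:free}, shows that freeness does appear on surfaces of non-constant negative curvature. Theorem \ref{t:scr} identifies the time at which it does so.

The mechanism is the fluctuation of the unstable Jacobian. An evolved symbol oscillates at a frequency which varies enormously from point to point, and we cut it into pieces of given frequency. Two trace identities show that an alternating product of pieces has negligible trace, unless two non-antipodal factors of the same kind have comparable frequencies. Such coincidences are controlled by a correlator of lower order, and the result follows by induction.

\subsection{Notation}
Let $X$ be a smooth compact connected oriented surface without boundary, of negative Gauss curvature. Put $P=\sqrt{-\Delta}$, and let $(\phi_j)$ be an orthonormal basis with $P\phi_j=\lambda_j\phi_j$. We denote by $\Psi^0$ the algebra of classical pseudodifferential operators of order $0$, and by $\sigma_A$ the principal symbol of $A$. We write
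$$A(t)=e^{itP}Ae^{-itP}.$$
Functions on $S^*X$ are extended to $T^*X\setminus0$ as homogeneous functions of degree $0$. The geodesic flow $g^t$ is the Hamiltonian flow of $|\xi|$. Let $\mu$ be the Liouville probability measure on $S^*X$, and $\chi>0$ its Lyapunov exponent. The \emph{Ehrenfest time} at frequency $\lambda$ is $t_E=\chi^{-1}\log\lambda$.

\subsection{Microcanonical states and freeness}
For a bounded operator $W$, put
$$\omega_\lambda(W)=\frac1{\#\{j:\lambda_j\le\lambda\}}\sum_{\lambda_j\le\lambda}\langle W\phi_j,\phi_j\rangle .$$
By the local Weyl law, $\omega_\lambda(A)\to\int\sigma_A\,d\mu$ for $A\in\Psi^0$. We call $A$ \emph{centered} if this integral vanishes.

\begin{maindefn}
The algebras $\Psi^0(t)$ and $\Psi^0$ are asymptotically free along $t=t(\lambda)$ if $\omega_\lambda(W)\to0$ whenever $W$ is a product of fixed centered operators, taken alternately at the times $t$ and $0$.
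\end{maindefn}

\subsection{Statement of results}

\begin{maintheo}\label{t:free}
Assume that the curvature of $X$ is not constant. Let $m\ge1$, and let $A_1,B_1,\dots,A_m,B_m\in\Psi^0$ be centered. For every $\epsilon>0$,
$$\omega_\lambda\big(A_1(t)B_1A_2(t)B_2\cdots A_m(t)B_m\big)\longrightarrow0\qquad(\lambda\to\infty),$$
uniformly for $(1+\epsilon)t_E\le t\le(\frac43-\epsilon)t_E$. The algebras $\Psi^0(t)$ and $\Psi^0$ are asymptotically free at these times. For $m\le2$ the displayed limit also holds in constant curvature.
\end{maintheo}

The case $m=2$ determines the scrambling time, at which the squared commutator of \cite{LO,MSS} saturates.

\begin{maintheo}\label{t:scr}
Let $X$ have negative curvature, constant or not. Let $A,B\in\Psi^0$ be self-adjoint, and suppose that $t/t_E\to\alpha$. Then
$$\omega_\lambda\big([A(t),B]^*[A(t),B]\big)\longrightarrow
\begin{cases}0,&0<\alpha<1,\\
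2\Var_\mu(\sigma_A)\Var_\mu(\sigma_B),&1<\alpha<\frac43.\end{cases}$$
\end{maintheo}

Let $\nu_A$ be the law of $\sigma_A$ under $\mu$, and let $\boxplus$ denote free convolution.

\begin{maincor}\label{c:conv}
Assume in addition that the curvature is not constant. The spectral distribution of $A(t)+B$ in the state $\omega_\lambda$ converges weakly to $\nu_A*\nu_B$ if $0<\alpha<1$, and to $\nu_A\boxplus\nu_B$ if $1<\alpha<\frac43$.
\end{maincor}

Freeness is expected to persist after $\frac43t_E$, which is the limit of our symbol calculus. We do not prove this, nor the case $m\ge3$ in constant curvature. The proof uses the average over frequencies in $\omega_\lambda$, and gives no statement about individual eigenfunctions.

\subsection{Relations to other work}
Fava, Kurchan and Pappalardi \cite{FKP} derive long-time freeness from the eigenstate thermalization hypothesis. It has been observed numerically for the kicked top \cite{VP} and for chaotic maps of the torus \cite{GGW}. A heuristic semiclassical theory of the saturation in Theorem \ref{t:scr} is given in \cite{RUR}. There are theorems for random Wigner Hamiltonians \cite{CES,CEH} and for generic dual-unitary circuits \cite{CK}. We know of no earlier proof of asymptotic freeness for the quantization of a fixed chaotic flow.

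Several of our tools have precedents. The exponent $\frac23$ in Egorov's theorem for the Weyl quantization goes back to Bouzouina and Robert \cite{BR}. Splitting the time into a forward and a backward half is used in \cite{AN}, and cutoffs in the unstable Jacobian are used in \cite{Ri,DJN}. Calculi adapted to the stable and unstable foliations are developed in \cite{DZ,DJN}. The idea that a large phase, bilinear in two families of frequencies, suppresses alternating correlators is familiar in gravitational scrambling \cite{PT}. The new step is the separation of scales in \S\ref{s:alt}, which reaches correlators of all orders.

\medskip
\noindent{\bf Conventions.} It is enough to work along a sequence $\lambda\to\infty$ with $t/t_E\to\alpha\in(0,1)\cup(1,\frac43)$. Put
$$h=1/\lambda,\qquad T=\log\lambda,\qquad s=t/2 .$$
Since $\omega_\lambda$ is invariant under the evolution, we may replace $A(t)$ and $B$ by $A(s)$ and $B(-s)$. We fix a small $\eta>0$ and set
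$$\gamma=\frac{\alpha+\eta}2,\qquad I=(\gamma-\eta,\gamma),\qquad M=h^{-\gamma}.$$
Thus $\chi s/T\to\alpha/2\in I$. If $\alpha<1$ we require $\gamma<\frac12$. If $\alpha>1$ we require
\begin{equation}\label{e:eta}
2\eta<\min\big(2\gamma-1,\ 1-\tfrac32\gamma\big).
\end{equation}
Symbols may depend on $h$, and all estimates are uniform for small $h$.

\section{Dynamics on $T^*X$}\label{s:dyn}

\subsection{An adapted frame}
The geodesic flow on $S^*X$ is Anosov and mixing, and its strong unstable and stable line fields are $C^1$ \cite{HP}. Let $U$ be an unstable vector field which projects to unit vectors on $X$ and commutes with the dilations of the fibres. Then
$$dg^u\,U=J_u\cdot U\circ g^u,\qquad \log J_u=\int_0^u\varphi\circ g^v\,dv ,$$
where the positive $C^1$ function $\varphi$ is the curvature of the unstable horocycles. We have $\chi=\int\varphi\,d\mu$, and $\|dg^u\|\asymp J_u$ for $u\ge0$ on compact subsets of $T^*X\setminus0$.

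Let $H$ generate $g^t$, let $\ecal=\xi\cdot\partial_\xi$, and let $R=|\xi|^{-1}\ecal$. The stable and unstable lines span the symplectic complement of $H$ and $R$. We can therefore normalize a $C^1$ stable vector field $S$ so that the Poisson bracket reads
\begin{equation}\label{e:poisson}
\{f,f'\}=Uf\,Sf'-Sf\,Uf'+Rf\,Hf'-Hf\,Rf'.
\end{equation}
Let $\ell^+$ and $\ell^-$ be the $1$-forms dual to $U$ and $S$ in the frame $(U,S,H,R)$.

\subsection{Fluctuations of the unstable Jacobian}
By Ratner's central limit theorem \cite{Ra}, $n^{-1/2}(\log J_n-\chi n)$ converges in law under $\mu$ to a centered Gaussian of variance $\varsigma^2$. The variance vanishes only if $\varphi-\chi$ is the derivative of a continuous function along the flow (see also \cite{PP}). In that case $\mu$, which is the equilibrium state of $-\varphi$, has maximal entropy. By Katok's theorem \cite{K}, the curvature is then constant. Hence
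\begin{equation}\label{e:var}
\varsigma>0\quad\text{if the curvature is not constant.}
\end{equation}

\begin{lem}\label{l:equi}
Let $n\to\infty$ along a sequence. Let $F_n=a\circ g^n$ with $a\in C^\infty(S^*X)$, or $F_n=\exp(i\theta_n\log J_n)$ with $\theta_n\to0$. Then
$$\int w(u)\Big(F_n(e^{uU}z)-\int F_n\,d\mu\Big)du\longrightarrow0 .$$
The convergence is uniform in $z$, and in $w$ ranging over a bounded equicontinuous family supported in a fixed interval.
\end{lem}

\begin{proof}
We first check that $F_n-\int F_n\,d\mu\to0$ weak-$*$ in $L^\infty(\mu)$. In the first case this is mixing. In the second case we argue as in \cite{E}. Since $F_n\circ g^1-F_n\to0$ uniformly, every weak-$*$ limit is $g^1$-invariant of mean zero, and so vanishes.

By a partition of unity we may assume that $w$ is supported near $0$. The maps $(u,v,r)\mapsto g^re^{vS}e^{uU}z$, $z\in S^*X$, form a compact family of $C^1$ charts on a fixed small cube. Fix a small $\epsilon>0$, and push forward the measure $\epsilon^{-2}w(u)\,du\,dv\,dr$ restricted to $0\le v,r\le\epsilon$. The resulting densities lie in a compact subset of $L^1(\mu)$, on which weak-$*$ convergence is uniform. Finally $|F_n\circ g^re^{vS}-F_n|\le C\epsilon$, because stable leaves are contracted exponentially.
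\end{proof}

\subsection{Derivatives of the flow}
For a tangent vector $w$ at $z$ and for $u\ge0$, put
$$|w|_{z,u}=J_u(z)\,|\ell^+_z(w)|+J_u(z)^{1/2}|w| .$$

\begin{lem}\label{l:der}
For $z$ in a compact subset of $T^*X\setminus0$, and in a fixed finite atlas,
$$|d^jg^u_z(w_1,\dots,w_j)|\le C_j(1+u)^{C_j}\prod_{i=1}^j|w_i|_{z,u}.$$
\end{lem}

\begin{proof}
For $j=1$ this holds because $dg^u$ is bounded on $\ker\ell^+$. Let $j\ge2$, and write $g^u$ as a composition of at most $1+u$ steps of time at most $1$. By the chain rule, $d^jg^u$ is a sum over the steps. The step ending at time $v$ contributes $dg^{u-v}$ applied to a bounded multilinear expression in derivatives of order less than $j$ of the preceding flow. By induction this contribution is at most
$$C(1+u)^C\,\frac{J_u}{J_v}\prod_i|w_i|_{z,v}.$$
Since $|w|_{z,v}\le(J_v/J_u)^{1/2}|w|_{z,u}$ and $j\ge2$, the estimate follows.
\end{proof}

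We need a smooth substitute for $\log J_u$. Let $\varphi_h$ be a mollification of $\varphi$ on $S^*X$ at scale $1/T$, and put $\kappa_u=\int_0^u\varphi_h\circ g^v\,dv$. For $0\le u\le s$,
\begin{equation}\label{e:kappa}
|\kappa_u-\log J_u|\le C,\qquad |d\kappa_u|+|d\log J_u|\le C\int_0^uJ_v\,dv\le CJ_u .
\end{equation}
In particular $1/J_u$ is Lipschitz, uniformly in $u$.

Let $f=c\,F(g^s,\kappa_s,\kappa_{s'})$, where $c\in C_c^\infty(T^*X\setminus0)$, $0\le s'\le s$, and $F$ is bounded with all its derivatives on $S^*X\times\R^2$. Lemma \ref{l:der} gives
\begin{equation}\label{e:der}
|d^jf_z(w_1,\dots,w_j)|\le C_jT^{C_j}\prod_i|w_i|_{z,s}.
\end{equation}

\subsection{Time reversal}
The map $(x,\xi)\mapsto(x,-\xi)$ reverses the flow and exchanges the stable and unstable lines. We write $\kappa^+=\kappa_s$ and $\kappa^-(x,\xi)=\kappa^+(x,-\xi)$. Every statement about $g^s,U,\ell^+,\kappa^+$ has a counterpart for $g^{-s},S,\ell^-,\kappa^-$, and we prove only the first. By the ergodic theorem,
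\begin{equation}\label{e:birk}
\kappa^\pm/T\longrightarrow\alpha/2\quad\text{in $\mu$-measure.}
\end{equation}

\section{Pseudodifferential calculus in a chart}\label{s:calc}

Take a chart $\Omega\subset X$ in which the area is Lebesgue measure. Let $\Op$ be the Weyl quantization on $\R^2$ with parameter $h$, and $\#$ the corresponding product of symbols. Put
$$\tau(W)=(2\pi h)^2\Tr W,\qquad \|W\|_2=\tau(W^*W)^{1/2}.$$
Then $\|\Op(f)\|_2=\|f\|_{L^2(\R^4)}$. We bound $\tau$ of a product by taking the norm $\|\cdot\|_2$ of two factors and the operator norm of the others. For $\mathbf f=(f_1,\dots,f_n)$ we write
$$\Lambda(\mathbf f)=\tau\big(\Op(f_1)\cdots\Op(f_n)\big)=\int f_1\#\cdots\#f_n\,dz .$$
In the rest of this section and in \S\ref{s:alt} we assume $\alpha>1$.

\subsection{Two symbol classes}
Fix a bounded open set $\ocal\subset\R^4$ whose closure lies in $T^*\Omega\setminus0$. We cut off $U,S,H,R,\ell^\pm$ outside a neighbourhood of $\overline\ocal$ and regard them as defined on $\R^4$. Put
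$$G^\pm_z(w)=M^2\ell_z^\pm(w)^2+M|w|^2,\qquad \tilde h=hM^{3/2}.$$
By \eqref{e:eta}, $\tilde h$ is a positive power of $h$, and $M^{-1/2}\le\tilde h$.

\begin{defn}
The class $S(1,G^\pm)$ consists of the symbols with $|d^jf_z(w_1,\dots,w_j)|\le C_j\prod_iG_z^\pm(w_i)^{1/2}$ for all $j\ge0$. Those supported in $\ocal$ form the class $\scal^\pm$. A function $c$ is \emph{slow} if $|\partial^\beta c|\le C_\beta M^{|\beta|/2}$ for all $\beta$.
\end{defn}

Slow functions belong to both classes $S(1,G^\pm)$. A function $f$ as in \eqref{e:der} belongs to $\scal^+$ if it is supported in $\ocal$ and $\kappa^+/T$ stays in a compact subset of $I$ on its support. Indeed, there we have $|w|_{z,s}\le h^\epsilon G_z^+(w)^{1/2}$ for some $\epsilon>0$, and this absorbs the powers of $T$.

\begin{lem}\label{l:calc}
If $f,f'\in S(1,G^\pm)$, with the same sign, then
$$\|\Op(f)\|\le C,\qquad \|\Op(f)\Op(f')-\Op(ff')\|\le C\tilde h .$$
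The constants are controlled by finitely many seminorms.
\end{lem}

\begin{proof}
Let $G^\sigma$ be the dual of $G=G^\pm$ with respect to $h^{-1}d\xi\wedge dx$. By the composition and boundedness theorems of the Weyl--H\"ormander calculus \cite[Theorems 18.5.4, 18.6.3]{Ho}, it suffices to show that $G$ is uniformly slowly varying and temperate, and that $G\le C\tilde h^2G^\sigma$.

Since $\ell^\pm$ is Lipschitz,
\begin{equation}\label{e:slow}
G_{z'}\le C\big(1+M|z-z'|^2\big)G_z .
\end{equation}
Also $G_z(w)\ge M|w|^2$ and $G^\sigma_z(w)\ge C^{-1}(hM)^{-2}|w|^2\ge M|w|^2$. These inequalities give slow variation and temperance. After an orthogonal symplectic change of basis, $\ell_z^\pm$ is a multiple of $dx_1$. Hence $\sup G_z/G_z^\sigma=h^2M(M^2|\ell_z^\pm|^2+M)\le C\tilde h^2$.
\end{proof}

Suppose that $n\ge4$ and that each $f_p$ belongs to $\scal^+$ or $\scal^-$. Then $\Lambda(\mathbf f)=O(1)$. By Lemma \ref{l:calc}, a slow factor can be moved from one entry of $\mathbf f$ to the next, and hence to any other, at the cost of $O(\tilde h)$.

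\subsection{Derivatives of symbols}
Coordinate derivatives $\partial_\nu$ map $\scal^\pm$ to $M\scal^\pm$. Let $Z$ be a vector field whose coefficients and their first derivatives are slow, and assume that $\ell^\pm(Z)=O(M^{-1/2})$ on $\ocal$. Then
\begin{equation}\label{e:Z}
Z\scal^\pm\subset M^{1/2}\scal^\pm .
\end{equation}
To see this, note that $Z$ has $G^\pm$-length $O(M^{1/2})$ on $\ocal$. Its derivatives along vectors of $G^\pm$-length one have Euclidean length $O(M^{-1/2})$, so they also have $G^\pm$-length $O(M^{1/2})$. Now apply the Leibniz rule.

Let $\tilde U,\tilde S,\tilde\ell^\pm$ be the mollifications of $U,S,\ell^\pm$ at scale $M^{-1/2}$. They differ from the originals by $O(M^{-1/2})$, and they are slow together with their first derivatives. Thus \eqref{e:Z} holds with the sign $+$ for
$$Z=\tilde S,\quad H,\quad R,\quad \partial_\nu-\tilde\ell^+_\nu\tilde U,$$
and with the sign $-$ for $Z=\tilde U$, $H$, $R$, $\partial_\nu-\tilde\ell^-_\nu\tilde S$.

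\subsection{Two trace identities}
We write $U_p\mathbf f$ and $S_p\mathbf f$ for the result of applying $\tilde U$ or $\tilde S$ to the $p$-th entry of $\mathbf f$.

\begin{prop}\label{p:ward}
Let $n\ge4$, and let each $f_p$ belong to $\scal^+$ or $\scal^-$. Then
\begin{equation}\label{e:W0}
\sum_p\Lambda(U_p\mathbf f)=O(M\tilde h),\qquad \sum_p\Lambda(S_p\mathbf f)=O(M\tilde h).
\end{equation}
If $L=L(h)\ge1$ and each $L^{-1}\ecal f_p$ belongs to the same class as $f_p$, then
\begin{equation}\label{e:W1}
\sum_{p\ne q}\sgn(q-p)\,\Lambda(U_pS_q\mathbf f)=O(Lh^{-1}+M^2\tilde h).
\end{equation}
\end{prop}

\begin{proof}
We have $\sum_\nu\int\partial_\nu\big[(\tilde U^\nu f_1)\#f_2\#\cdots\#f_n\big]dz=0$, and $\partial_\nu$ is a derivation of $\#$. Expand, and move the slow factor $\tilde U^\nu$ to the entry that is differentiated. This costs $O(M\tilde h)$, and the term containing $\operatorname{div}\tilde U$ is $O(1)$. The same applies to $\tilde S$, which proves \eqref{e:W0}.

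Write $\{f,f'\}=\sum\Pi^{\nu\nu'}\partial_\nu f\,\partial_{\nu'}f'$, and put
$$\mathcal D=\sum_{p<q}\sum_{\nu,\nu'}\Pi^{\nu\nu'}\partial^{(p)}_\nu\partial^{(q)}_{\nu'},$$
where the superscript indicates the entry that is differentiated. The function $f_1\#\cdots\#f_n$ is the restriction to the diagonal of $e^{h\mathcal D/2i}(f_1\otimes\cdots\otimes f_n)$. Each term of $\mathcal D$ contains exactly one $\xi$-derivative, so $[\sum_p\ecal^{(p)},\mathcal D]=-\mathcal D$. Since $\int\ecal F\,dz=-2\int F\,dz$, we obtain the exact identity
$$\frac h{2i}\Lambda(\mathcal D\mathbf f)=2\Lambda(\mathbf f)+\sum_p\Lambda(\ecal^{(p)}\mathbf f).$$
Hence $\Lambda(\mathcal D\mathbf f)=O(L/h)$. By \eqref{e:poisson}, on $\ocal$ we have
$$\Pi^{\nu\nu'}=\tilde U^\nu\tilde S^{\nu'}-\tilde S^\nu\tilde U^{\nu'}+R^\nu H^{\nu'}-H^\nu R^{\nu'}+M^{-1/2}r^{\nu\nu'},$$
with $r^{\nu\nu'}$ slow. Insert this in the $p$-th entry, and move the second factor of each of the four products to the $q$-th entry. This costs $O(M^2\tilde h)$. The terms with $H$ and $R$ are $O(M)$ by \eqref{e:Z}, and the terms with $r^{\nu\nu'}$ are $O(M^{3/2})$. What remains is the left side of \eqref{e:W1}.
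\end{proof}

\section{Alternating traces in a chart}\label{s:alt}

\subsection{Graded symbols}
A \emph{width} is a number $N=N(h)$ with $(\log T)^2\le N\le(\log T)^C$ for some $C$. Thus $e^N$ exceeds every power of $T$, while $e^N=h^{-o(1)}$. Given a width and a sign, we call $f$ \emph{tame at scale $k$} if
$$f,\qquad e^{-N}\ecal f,\qquad e^{-k-N}\partial_\nu f\quad(\nu=1,\dots,4)$$
belong to $\scal^\pm$.

\begin{defn}\label{d:graded}
A \emph{graded symbol} of type $\pm$ and width $N$ is a sum $f=\sum_kf_k$, over integers $k$ with $k/T$ in a fixed compact subset of $I$, with the following properties uniformly in $k$.
\begin{itemize}
\item[(i)] $f_k$ is supported in a fixed compact subset of $\ocal$, and $|\kappa^\pm-k|\le N$ on its support. Each point lies in a bounded number of these supports.
\item[(ii)] $f_k=e^{-k}\sum_\nu\partial_\nu v_k^\nu$, where $f_k$ and the $v_k^\nu$ are tame at scale $k$.
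\end{itemize}
\end{defn}

Graded symbols belong to $\scal^\pm$, and remain graded if the width is increased. If $f$ is graded, then so are $\bar f$ and $\sum_ke^{i\theta k}f_k$, uniformly in $\theta\in\R$. The next lemma provides the two examples we need.

\begin{lem}\label{l:graded}
Let $c\in C_c^\infty(\ocal)$, $\Theta\in C_c^\infty(I)$ and $f=c\,\Theta(\kappa^\pm/T)F$.
\begin{itemize}
\item[(a)] If $F=a\circ g^{\pm s}$ with $a$ smooth of mean zero, there is a graded symbol $f'$ of type $\pm$ with $\sup|f-f'|\to0$.
\item[(b)] Assume that the curvature is not constant. Let $F=e^{i\vartheta\kappa^\pm/K}$, where $\vartheta\ne0$ is fixed and $K$ is a width. For every $\epsilon>0$ there is a graded symbol $f'$ of type $\pm$ with $\sup|f-f'|\le\epsilon$ for small $h$.
\end{itemize}
\end{lem}

\begin{proof}
In case (a) let $n=(\log T)^2$. In case (b) let $n=LK^2$, with $L$ a large constant. Take $\psi\in C_c^\infty(-1,1)$ with $\sum_k\psi(\cdot-k)=1$. Let $\delta$ be a smooth probability density on $\R^4$ supported in a ball of small radius $r_0$ about $0$, and let $\delta_k=e^{4k}\delta(e^k\,\cdot)$. Put
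$$f_k^0=\psi(\kappa_{s-n}-k)f,\qquad f'_k=f_k^0-\delta_k*f_k^0,\qquad f'=\sum_kf_k' .$$
Only indices with $k/T$ within $O(n/T)$ of $\supp\Theta$ occur.

\emph{The symbol $f'$ is graded.} On $\supp f_k^0$ we have $J_{s-n}\asymp e^k$. Since $1/J_{s-n}$ is uniformly Lipschitz and $r_0$ is small, this remains true within distance $O(r_0e^{-k})$ of that support. There $\kappa_{s-n}=k+O(1)$ and $\kappa_s=k+O(n)$. This proves (i) for $N=Cn$ with $C$ large.

On $\supp f_k^0$ we have $J_s\le e^{k+O(n)}$, so \eqref{e:der} shows that $f_k^0$ and $e^{-k-N}\partial_\nu f_k^0$ lie in $\scal^+$. All factors of $f_k^0$ except $c$ are homogeneous of degree $0$, so $\ecal f_k^0\in\scal^+$ as well. Thus $f_k^0$ is tame at scale $k$. The same holds for its translates by vectors $y$ with $|y|\le e^{-k}\le M^{-1/2}$. This follows from \eqref{e:slow} and the formula
$$\ecal[f_k^0(\cdot-y)]=(\ecal f_k^0+y_\xi\cdot\partial_\xi f_k^0)(\cdot-y).$$
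Therefore (ii) holds, with
$$v_k^\nu(z)=\int_0^1\!\!\int\delta(y)\,y_\nu\,f_k^0(z-re^{-k}y)\,dy\,dr .$$

\emph{The difference is small.} We have $f-f'=\sum_k\delta_k*f_k^0$, with a bounded number of non-zero terms at each point $z$. Consider one such term. On the ball $B(z,r_0e^{-k})$, the function $f$ equals a bounded constant times $F_n\circ g^{s-n}$, up to $o(1)$. Here $F_n=a\circ g^n$ in case (a), and $F_n=\exp(i\vartheta K^{-1}\log J_n)$ in case (b).

Parametrize this ball by $e^{rU}y$, with $y$ in a three-dimensional disc through $z$ orthogonal to $U(z)$. Since $U$ is $C^1$, Lebesgue measure is $(|U(z)|+o(1))\,dy\,dr$. For fixed $y$ we have $g^{s-n}e^{rU}y=e^{uU}g^{s-n}y$, where $du/dr=J_{s-n}(e^{rU}y)\asymp e^k$. By \eqref{e:kappa}, the weight
$$w(u)=\Big[\delta\big(e^k(z-\cdot)\big)\,\psi(\kappa_{s-n}-k)\,e^kJ_{s-n}^{-1}\Big](e^{rU}y)$$
is uniformly bounded and Lipschitz in $u$, and is supported in a bounded interval. Apply Lemma \ref{l:equi} on each curve, and integrate over the disc, which has volume $O(e^{-3k})$. This gives
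$$|\delta_k*f_k^0(z)|\le C\Big|\int F_n\,d\mu\Big|+o(1),$$
uniformly in $z$ and $k$, with $C$ independent of $L$. In case (a) the integral vanishes. In case (b) its modulus tends to $\exp(-\varsigma^2\vartheta^2L/2)$, which by \eqref{e:var} is as small as we wish.
\end{proof}

\subsection{Separated scales}
Let $m\ge2$. Let $f^{(1)},\dots,f^{(2m)}$ be graded symbols of a common width $N$, of type $+$ at odd positions and of type $-$ at even positions. For $\mathbf k=(k_1,\dots,k_{2m})$ put
$$\Lambda_{\mathbf k}=\Lambda\big(f^{(1)}_{k_1},\dots,f^{(2m)}_{k_{2m}}\big).$$
Let $\pcal$ be the set of pairs $p<q$ of the same parity with $q-p\ne m$. These are the pairs of the same type which are not antipodal in the cyclic order.

\begin{lem}\label{l:sep}
If $|k_p-k_q|\ge3N$ for all $(p,q)\in\pcal$, then $\Lambda_{\mathbf k}=O(e^{-N})$.
\end{lem}

\begin{proof}
Write $\approx$ for equality up to $O(e^{-N})$. All the $e^{k_p}$ are at least $h^\eta M$. By \eqref{e:eta}, for all $p,q$,
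\begin{equation}\label{e:negl}
e^{-k_p}M^{1/2}\approx0,\qquad e^{-k_p-k_q}\big(e^Nh^{-1}+M^2\tilde h+M^{3/2}\big)\approx0 .
\end{equation}

Let $i$ be an odd position and $j$ an even position at which $k_p$ is maximal among positions of that parity. Let $\mathbf v$ be obtained from $(f^{(p)}_{k_p})_p$ by replacing the entries $i$ and $j$ by the corresponding functions $\sum_\nu\tilde\ell^\pm_\nu v_k^\nu$, with $v_k^\nu$ as in Definition \ref{d:graded}. The $p$-th entry of $\mathbf v$ is tame at scale $k_p$. Put
$$x_{pq}=e^{-k_i-k_j}\Lambda(U_pS_q\mathbf v).$$
Apply \eqref{e:Z} to the fields $\partial_\nu-\tilde\ell_\nu^+\tilde U$ and $\partial_\nu-\tilde\ell_\nu^-\tilde S$. With \eqref{e:negl}, this gives $\Lambda_{\mathbf k}\approx x_{ij}$.

If $p$ is even or $q$ is odd, then $\Lambda(U_pS_q\mathbf v)=O(M^{3/2})$ by \eqref{e:Z}, so $x_{pq}\approx0$. This covers $p=q$, with the two derivatives in either order. If $p$ is odd and $q$ is even, tameness gives
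$$|x_{pq}|\le C\exp(k_p-k_i+k_q-k_j+2N).$$
By the hypothesis, $x_{pq}\approx0$ unless $p\equiv i$ and $q\equiv j$ modulo $m$.

Now apply \eqref{e:W0} to $M^{-1}S_q\mathbf v$ and to $M^{-1}U_p\mathbf v$, and apply \eqref{e:W1} to $\mathbf v$ with $L=e^N$. By \eqref{e:negl},
\begin{equation}\label{e:lin}
\sum_px_{pq}\approx0,\qquad\sum_qx_{pq}\approx0,\qquad\sum_{p\ne q}\sgn(q-p)\,x_{pq}\approx0 .
\end{equation}
If $m$ is odd, only $x_{ij}$ survives, and the first relation gives $x_{ij}\approx0$.

If $m$ is even, let $i'$ and $j'$ be the positions antipodal to $i$ and $j$. The first two relations give $x_{ij}\approx-x_{i'j}\approx-x_{ij'}\approx x_{i'j'}$. The third becomes
$$\big[\sgn(j-i)-\sgn(j-i')-\sgn(j'-i)+\sgn(j'-i')\big]\,x_{ij}\approx0 .$$
Exactly one of $j,j'$ lies between $i$ and $i'$, so the bracket is $\pm2$.
\end{proof}

\subsection{Induction on the length}

\begin{prop}\label{p:main}
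Let $m\ge2$, and if $m\ge3$ assume that the curvature is not constant. For graded symbols of alternating types,
$$\Lambda\big(f^{(1)},\dots,f^{(2m)}\big)\longrightarrow0 .$$
\end{prop}

\begin{proof}
Let $N$ be a common width. Take an even function $D\in C_c^\infty(-4,4)$ equal to $1$ on $[-3,3]$, and put $D_{pq}=D((k_p-k_q)/N)$. By Lemma \ref{l:sep},
$$\sum_{\mathbf k}\Lambda_{\mathbf k}\prod_{(p,q)\in\pcal}(1-D_{pq})=O(T^{2m}e^{-N})\longrightarrow0 .$$
If $m=2$, then $\pcal$ is empty and we are done. Let $m\ge3$, and assume the proposition for all smaller values of $m$ and all widths. Expanding the product, we must show that
\begin{equation}\label{e:ties}
\sum_{\mathbf k}\Lambda_{\mathbf k}\prod_{(p,q)\in\pcal'}D_{pq}\longrightarrow0
\end{equation}
for each non-empty $\pcal'\subset\pcal$.

\emph{Reduction to one pair.} Select a pair in $\pcal'$, and write the other factors $D_{pq}$ as Fourier integrals. This only multiplies the pieces $f_k^{(p)}$ by phases $e^{i\theta k}$. Hence \eqref{e:ties} is the integral, against a fixed integrable density, of sums of the form
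$$\Sigma(W_1)=\sum_{k,k'}D\Big(\frac{k-k'}N\Big)\,\tau\big(\Op(f_k)\,W_1\Op(f'_{k'})\,W_2\big).$$
Here $f$ and $f'$ are graded symbols of the same type, say $+$. The operators $W_1,W_2$ are alternating products of quantized graded symbols, which begin and end with type $-$. The selected pair is not antipodal. By cyclicity of the trace we may therefore assume that $W_1$ has $r-1$ factors, where $2\le r<m$.

Writing the remaining factor $D$ as a Fourier integral as well, we see that
\begin{equation}\label{e:sigma}
|\Sigma(W)|\le C\|W\|_2\,\|W_2\|_2\le C\|W\|_2
\end{equation}
for every Hilbert--Schmidt operator $W$ in place of $W_1$. By dominated convergence, it suffices to prove that $\Sigma(W_1)\to0$.

\emph{Restriction of $W_1$ to nearby scales.} Choose real $c\in C_c^\infty(\ocal)$ and $\Theta\in C_c^\infty(I)$ so that $c\,\Theta(\kappa^+/T)=1$ on the supports of all the $f_k$ and $f'_k$. Put
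$$E_\vartheta=\Op\big(c\,\Theta(\kappa^+/T)\,e^{i\vartheta\kappa^+/N}\big).$$
These symbols lie in $\scal^+$, with seminorms of polynomial growth in $\vartheta$. Take a Schwartz function $\Phi$ with $\int\Phi(\vartheta)e^{i\vartheta x}d\vartheta=1$ for $|x|\le6$, and set
$$W_1'=\int\Phi(\vartheta)\,E_\vartheta W_1E_\vartheta^*\,d\vartheta .$$
If $|k-k'|\le4N$, then $|\kappa^+(z)-\kappa^+(z')|\le6N$ for $z\in\supp f_k$ and $z'\in\supp f'_{k'}$. Consequently
$$\int\Phi(\vartheta)\,\big(f_ke^{i\vartheta\kappa^+/N}\big)\otimes\big(e^{-i\vartheta\kappa^+/N}f'_{k'}\big)\,d\vartheta=f_k\otimes f'_{k'}$$
in the Schwartz space of $\R^8$. For fixed $h$, the bilinear form $(u,u')\mapsto\tau(\Op(u)W_1\Op(u')W_2)$ is a tempered distribution on $\R^8$. We apply it to this identity and use Lemma \ref{l:calc}. After summing over $k$ and $k'$, we obtain
$$\Sigma(W_1)=\Sigma(W_1')+O(T^2\tilde h).$$
By \eqref{e:sigma}, it remains to show that $\|W_1'\|_2\to0$.

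\emph{A shorter word.} By Lemma \ref{l:calc} again,
$$\|W_1'\|_2^2=\iint\Phi(\vartheta)\overline{\Phi(\vartheta')}\,\tau\big(\Op(b)\,W_1\Op(\bar b)\,W_1^*\big)\,d\vartheta\,d\vartheta'+O(\tilde h),$$
where $b=c^2\,\Theta^2(\kappa^+/T)\,e^{i(\vartheta-\vartheta')\kappa^+/N}$. The trace is bounded uniformly in $\vartheta,\vartheta'$, since $\|b\|_{L^2}\le C$.

Fix $\vartheta\ne\vartheta'$ and $\epsilon\in(0,1)$. By Lemma \ref{l:graded}(b), we can replace $b$ by a graded symbol of type $+$, changing the trace by at most $C\epsilon$. The new trace is that of an alternating word of $2r$ graded symbols. It tends to $0$ by the induction hypothesis. Thus the integrand tends to $0$ almost everywhere, and dominated convergence completes the proof.
\end{proof}

\section{Asymptotic freeness on the surface}\label{s:proofs}

\subsection{Reduction to charts}
We now allow both ranges of $\alpha$, and use $\tau$ and $\|\cdot\|_2$ also for operators on $X$. Let $\zeta\in C_c^\infty(0,1)$ with $0\le\zeta\le1$, and let $\rho\in C_c^\infty(\Omega)$. Put
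$$\Gamma=\rho\,\zeta(hP),\qquad c(x,\xi)=\rho(x)\zeta(|\xi|),$$
and take $\ocal\supset\supp c$. Fix $\Theta\in C_c^\infty(I)$ equal to $1$ near $\alpha/2$. For $A\in\Psi^0$ let
$$f_A^\pm=c\,\Theta(\kappa^\pm/T)\,\sigma_A\circ g^{\pm s}.$$
The operators $\Op(f_A^\pm)$ are uniformly bounded. For $\alpha>1$ this follows from Lemma \ref{l:calc}. For $\alpha<1$ we have $|\partial^\beta f_A^\pm|\le C_\beta h^{-\gamma|\beta|}$ with $\gamma<\frac12$, so the usual calculus \cite[Chapter 4]{Z} applies. Up to $O(h^\infty)$ these operators have kernels supported in $\Omega\times\Omega$, and we regard them as acting on $X$. The following form of Egorov's theorem is proved in \S\ref{s:app}.

\begin{prop}\label{p:egorov}
We have
$$\|\Gamma A(\pm s)-\Op(f_A^\pm)\|_2+\|A(\pm s)\Gamma-\Op(f_A^\pm)\|_2\longrightarrow0 .$$
\end{prop}

Let $W=A_1(\varepsilon_1s)\cdots A_n(\varepsilon_ns)$, with $n\ge2$, $A_p\in\Psi^0$ and arbitrary signs $\varepsilon_p$. Choose finitely many cutoffs $\rho_l$, each supported in a chart, with $\sum_l\rho_l^n=1$. The trace norm of $\zeta(hP)^n-\sum_l\Gamma_l^n$ is $O(h^{-1})$. By Proposition \ref{p:egorov}, $\|[\Gamma_l,A_p(\pm s)]\|_2\to0$. We may therefore distribute the $n$ factors $\Gamma_l$ among the factors of $W$, and then replace each product by the quantization of its symbol. This gives
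\begin{equation}\label{e:red}
\tau\big(\zeta(hP)^nW\big)=\sum_l\Lambda\big(f^{\varepsilon_1}_{A_1,l},\dots,f^{\varepsilon_n}_{A_n,l}\big)+o(1),
\end{equation}
where the index $l$ refers to the chart and its cutoff.

Let $V$ be the volume of $\{|\xi|\le1\}\subset T^*X$. By Weyl's law,
\begin{equation}\label{e:weyl}
\limsup\big|V\omega_\lambda(W)-\tau(\zeta(hP)^nW)\big|\le\prod_p\|A_p\|\int_{|\xi|\le1}\big(1-\zeta(|\xi|)^n\big)\,dz .
\end{equation}
The right side can be made arbitrarily small by the choice of $\zeta$.

We note two consequences. First, $\Lambda$ is cyclic, so a cyclic permutation of the factors changes $\omega_\lambda(W)$ by $o(1)$. Second, $\Lambda(\mathbf f)=\int f_1\cdots f_n\,dz$ exactly if $n=2$, and up to $o(1)$ if $\alpha<1$. With \eqref{e:birk}, this yields
\begin{equation}\label{e:class}
\omega_\lambda(W)=\int\prod_p\sigma_{A_p}\circ g^{\varepsilon_ps}\,d\mu+o(1)\qquad\text{if $n=2$ or $\alpha<1$.}
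\end{equation}

\subsection{Proof of Theorem \ref{t:free}}
For $m=1$ the limit follows from \eqref{e:class} and mixing. For $m\ge2$, apply \eqref{e:red} with $n=2m$ and alternating signs. By Lemma \ref{l:graded}(a), each symbol differs from a graded one by $o(1)$ in $L^2$. All the operators involved are uniformly bounded, so replacing the symbols changes $\Lambda$ by $o(1)$. Proposition \ref{p:main} shows that the right side of \eqref{e:red} tends to $0$, and \eqref{e:weyl} gives the stated limit. Non-constant curvature was used only for $m\ge3$.

By cyclicity the same limit holds for even alternating words that begin with a $B$. In an odd alternating word of length at least $3$, cyclicity lets us merge the first and last factors. We write their product as a centered operator plus a scalar. This leaves an even word and a shorter odd word, and asymptotic freeness follows by induction. \qed

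\subsection{Proof of Theorem \ref{t:scr} and Corollary \ref{c:conv}}
If $\alpha<1$, then \eqref{e:class} and mixing show that the mixed moments of $A(t)$ and $B$ converge to those of commuting independent variables with laws $\nu_A$ and $\nu_B$. This gives both statements in that range.

Let $\alpha>1$. For Theorem \ref{t:scr} we may assume that $A$ and $B$ are centered. By cyclicity,
$$\omega_\lambda\big([A(t),B]^*[A(t),B]\big)=2\omega_\lambda\big(A^2(t)B^2\big)-2\omega_\lambda\big(A(t)BA(t)B\big)+o(1).$$
The first term tends to $2\Var_\mu(\sigma_A)\Var_\mu(\sigma_B)$, by \eqref{e:class} and mixing. The second tends to $0$ by the case $m=2$ of Theorem \ref{t:free}.

In non-constant curvature, asymptotic freeness and the local Weyl law show that the moments of $A(t)+B$ converge to those of $\nu_A\boxplus\nu_B$. The operators are uniformly bounded, so the spectral distributions converge weakly. \qed

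\section{Appendix: Egorov's theorem in Hilbert--Schmidt norm}\label{s:app}

We prove Proposition \ref{p:egorov}. Consider symbols supported in a fixed compact subset of $T^*X\setminus0$ and satisfying
\begin{equation}\label{e:iso}
|\partial^\beta f|\le C_\beta M^{|\beta|}.
\end{equation}
Put $\epsilon_h=hM+h^2M^3$. Since $\gamma<\frac23$, this is bounded by a positive power of $h$. All operator remainders below are measured in $\|\cdot\|_2$.

\subsection{Changes of chart}
In a chart, $\Op(f)$ has a kernel $K(y,v)$, where $y$ is the midpoint and $v$ the difference of the two variables. Plancherel's formula gives
\begin{equation}\label{e:ker}
h\,\|v^\beta\partial_y^{\beta'}\partial_v^{\beta''}K\|_{L^2}\le C(hM)^{|\beta|}M^{|\beta'|}h^{-|\beta''|}.
\end{equation}
In particular, cutting off the kernel to a fixed neighbourhood of $v=0$ changes the operator by $O(h^\infty)$.

Let $\varkappa$ be an area-preserving change of coordinates. The quantization of the transported symbol has kernel $K\circ\Xi_0$, and the transported operator has kernel $K\circ\Xi_1$. Here, with $y_\pm=y\pm v/2$,
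$$\Xi_0=\big(\varkappa(y),\varkappa'(y)v\big),\qquad \Xi_1=\Big(\frac{\varkappa(y_+)+\varkappa(y_-)}2,\ \varkappa(y_+)-\varkappa(y_-)\Big).$$
We have $\Xi_1-\Xi_0=(O(|v|^2),O(|v|^3))$. For small $|v|$, the convex combinations of $\Xi_0$ and $\Xi_1$ are diffeomorphisms with Jacobian close to $1$, and their second component has size comparable to $|v|$. The two operators therefore differ by at most
$$Ch\big(\||v|^2\nabla_yK\|_{L^2}+\||v|^3\nabla_vK\|_{L^2}\big)+O(h^\infty)=O(h^2M^3).$$

Using a partition of unity $\sum_l\psi_l=1$ on $X$, define $\Op_X(f)=\sum_l\Op_l(\psi_lf)$, where $\Op_l$ is the cut-off quantization in the $l$-th chart. Then $\|\Op_X(f)\|_2\le C\|f\|_{L^2}$. For $f$ supported over any one chart, $\Op_X(f)=\Op(f)+O(\epsilon_h)$.

\subsection{Products and commutators}
Let $Q$ be a compactly microlocalized semiclassical pseudodifferential operator with principal symbol $q$. We claim that $Q\Op_X(f)$ and $\Op_X(f)Q$ both equal $\Op_X(qf)+O(\epsilon_h)$, and that
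\begin{equation}\label{e:comm}
\frac ih[Q,\Op_X(f)]=\Op_X(\{q,f\})+O(\epsilon_h).
\end{equation}

In a chart, $Q$ is locally $\Op(q+hq_1)$ with $q_1$ bounded in the Schwartz space. Expand $q$ and $q_1$ in plane waves. The two Weyl products of $f$ with $e^{i\langle w,z\rangle}$ are $e^{i\langle w,z\rangle}f(z\pm\frac h2w^\sharp)$, where $w^\sharp$ is the symplectic dual of $w$. Taylor's formula in $L^2$ gives a remainder $O(hM)$ in the product formulae. In the commutator the even terms cancel, so $q$ leaves a remainder $O(h^2M^3)$, while $hq_1$ contributes $O(hM)$.

When we sum over the charts, the commutator has the additional term $\sum_l\Op_l(\{q,\psi_l\}f)$. This is $O(\epsilon_h)$ by the change of chart estimate, since $\sum_l\{q,\psi_l\}=0$. The claim follows.

\subsection{Propagation}
Take $\zeta_1\in C_c^\infty(0,\infty)$ equal to $1$ near $\supp\zeta$. Take a real $q_0\in C_c^\infty(0,\infty)$ with $q_0(r)=r$ near $\supp\zeta_1$. Put $Q=q_0(hP)$ and $A'=\zeta_1(hP)A\,\zeta_1(hP)$, so that $A'(s)=e^{isQ/h}A'e^{-isQ/h}$. For $0\le u\le s$, let
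$$f_u=\zeta_1(|\xi|)^2\;\Theta\Big(\frac1T\int_{u-s}^u\varphi_h\circ g^v\,dv\Big)\;\sigma_A\circ g^u .$$
Then $f_u=f_0\circ g^u$, so $\partial_uf_u=\{q_0(|\xi|),f_u\}$.

If $z\in\supp f_u$, then $J_s(g^{u-s}z)\le h^\epsilon M$ for some fixed $\epsilon>0$. It follows that $\|dg^v_z\|\le Ch^\epsilon M$ for $u-s\le v\le u$. For negative $v$ we use here that a symplectic matrix and its inverse have the same norm. By Lemma \ref{l:der} and its time reversal, $f_u$ satisfies \eqref{e:iso} uniformly in $u$. Duhamel's formula and \eqref{e:comm} now give
$$e^{isQ/h}\Op_X(f_0)e^{-isQ/h}=\Op_X(f_s)+O(s\epsilon_h).$$

By \eqref{e:birk} and the invariance of $\mu$, $f_0\to\zeta_1^2\sigma_A$ in $L^2$. Hence $\Op_X(f_0)=A'+o(1)$, and therefore $A'(s)=\Op_X(f_s)+o(1)$. Finally, the operators $\zeta(hP)(A-A')$, $(A-A')\zeta(hP)$ and $[\rho,\zeta(hP)]$ are $o(1)$, and $\zeta(hP)$ commutes with the evolution. We conclude that $\Gamma A(s)$ and $A(s)\Gamma$ both equal $\Op_X(cf_s)+o(1)=\Op(f_A^+)+o(1)$. \qed

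\end{document}
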